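\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\bt}{\bar\theta}
\newcommand{\vt}{\vartheta}
\newcommand{\bK}{\mathbf K}
\newcommand{\be}{\mathbf e}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}

\title{Existence and stability of curved flames\\ in a thermally expanding gas}
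\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study deflagration waves of the reacting Navier--Stokes equations at zero Mach number and unit Lewis number, in a two-dimensional channel with slip walls. For small heat release $\delta$ and channel width $2\pi a/\delta$, where $a>1$ is any number other than an odd integer, we construct a curved traveling flame and prove that it is nonlinearly orbitally stable, with asymptotic phase and exponential rate. No spectral hypothesis is made. The front is close to a pole solution of the Michelson--Sivashinsky equation, and its speed exceeds that of the planar flame by an explicit amount of order $\delta^2$. This justifies, from the equations of motion, the classical description of the state in which the Darrieus--Landau instability saturates. For every value of the heat release, we show further that curved flames bifurcate from the planar one and travel strictly faster.
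\end{abstract}

\maketitle

\section{Introduction}

In this paper, we construct curved deflagration waves of the reacting Navier--Stokes equations at zero Mach number and determine their stability. Specifically, we (i) show that, for small heat release, wide channels carry curved flames with the shape and speed predicted by Sivashinsky's theory, (ii) prove that these flames are nonlinearly stable, and (iii) show that curved flames, faster than the planar one, exist for every value of the heat release.

Lyng, Raoofi, Texier and Zumbrun \cite{LRTZ} reduced the one-dimensional stability of combustion waves, with artificial viscosity, to an Evans function condition. They left open the existence and stability of deflagrations. They also pointed out that a one-dimensional answer would have limited physical meaning, because of transverse instabilities. The principal one is that of Darrieus and Landau \cite{Da,La}, according to which the expansion of the burning gas wrinkles a planar flame in any sufficiently wide channel. The physical question is therefore what replaces the planar flame, how fast it moves, and whether it is stable. Theorems \ref{T1} and \ref{T2} answer these questions for small heat release.

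\subsection{The combustion model}
At zero Mach number \cite{MS,Al}, the reacting Navier--Stokes equations for an ideal gas with one-step chemistry and constant transport coefficients take the form
\begin{equation}\label{model}
\left\{\begin{aligned}
\rho(\theta_t+u\cdot\nabla\theta)&=\Delta\theta+f(\theta),\\
\rho(u_t+u\cdot\nabla u)+\nabla p&=\mu\Delta u,\\
\Div u&=\delta\big(\Delta\theta+f(\theta)\big),\qquad \rho=(1+\delta\theta)^{-1}.
\end{aligned}\right.
\end{equation}
Here $1+\delta\theta$ is the temperature, $\delta>0$ the heat release, and $\mu>0$ the Prandtl number. Given the first equation, the third is conservation of mass. The Lewis number is one and the enthalpy is uniform, so that the mass fraction of reactant is $1-\theta$. Thus $f(\theta)=(1-\theta)\phi(\theta)$, where the ignition function $\phi$ is smooth, zero for $\theta\le\theta_i$ and positive for $\theta>\theta_i$, with $0<\theta_i<1$.

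We pose \eqref{model} for $(x,y)\in\RR\times(0,\ell)$, with adiabatic slip walls: $\partial_y\theta=\partial_yu_1=u_2=0$ at $y=0,\ell$. Equivalently, all functions are $2\ell$-periodic in $y$, with $\theta,u_1,p$ even and $u_2$ odd. These symmetries are imposed throughout.

There is a unique planar flame up to translation; see, e.g., \cite{BNS}. We choose units so that its speed is one. In its own frame it is given by
\begin{equation}\label{planar}
\bt'=\bt''+f(\bt),\quad \bt(-\infty)=0,\quad \bt(0)=\theta_i,\quad \bt(+\infty)=1,\qquad \bar u=(1+\delta\bt)\be_1,
\end{equation}
with $\bt'>0$. Let $\alpha$ be the positive root of $\alpha^2+\alpha+f'(1)=0$. The functions $\bt'$, $\bar f:=f(\bt)$ and their derivatives are $O(e^{-\min(1,\alpha)|x|})$, and $\int\bar f\,dx=1$. We fix $\beta$ with $0<2\beta<\min(1,\alpha)$, and write $H^s_\beta$ for the Sobolev space with weight $\cosh\beta x$.

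\begin{defi}
A \emph{traveling flame} of speed $c$ is a smooth steady solution of \eqref{model} with $\theta-\bt\in H^2_\beta$, $u\to c\be_1$ as $x\to-\infty$, and $u\to c(1+\delta)\be_1$ as $x\to+\infty$. It is \emph{curved} if $\partial_y\theta\not\equiv0$ in the reaction zone $\{\theta>\theta_i\}$.
\end{defi}

Let $\bK=\nabla\Delta^{-1}$, normalized to vanish at $x=-\infty$ (see Section \ref{flowops}). The velocity fields that satisfy the constraint in \eqref{model}, with inflow $c\be_1$, are those of the form
\begin{equation}\label{helm}
u=c\be_1+\delta\nabla\theta+\delta\bK f(\theta)+V,\qquad \Div V=0.
\end{equation}
We use $(\theta,V)$ as the state variable.

\subsection{Statement of the results}
Sivashinsky \cite{Si,MiS} derived formally that, for small $\delta$ and $\ell=2\pi a/\delta$, the front $x=F(Y,\tau)$ obeys
\begin{equation}\label{MS}
F_\tau=F_{YY}+a|D|F-\tfrac12F_Y^2+s,\qquad Y=\pi y/\ell,\quad \tau=(\pi/\ell)^2t.
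\end{equation}
Here $|D|e^{ikY}=|k|e^{ikY}$, and the constant $s$ accounts for the speed of the frame. Flat fronts are unstable solutions of \eqref{MS} when $a>1$.

Let $a>0$ not be an odd integer, and define the integer $N\ge0$ by
$$2N-1<a<2N+1.$$
There are unique numbers $0<b_1<\dots<b_N$ such that, with $b_{-j}=-b_j$,
\begin{equation}\label{poles}
\sum_{k\ne j}\coth\frac{b_j-b_k}2=a\sgn j,\qquad j,k\in\{\pm1,\dots,\pm N\}.
\end{equation}
They determine a steady solution of \eqref{MS}, the \emph{pole solution} of \cite{TFH}:
\begin{equation}\label{Fa}
F_a(Y)=-2\sum_{j=1}^N\log(\cosh b_j-\cos Y),\qquad s_a=2N(a-N).
\end{equation}
Our first main theorem is that it corresponds to an exact flame.

\begin{theo}\label{T1}
Let $a$, $N$ be as above. There is $\delta_0>0$ such that, for $0<\delta<\delta_0$, system \eqref{model} has a traveling flame $(\theta_*,u_*)$ in the channel of width $\ell=2\pi a/\delta$, with
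$$
\theta_*(x,y)=\bt\big(x-F(\pi y/\ell)\big)+O(\delta^2)\ \text{ uniformly},\qquad \|F-F_a\|_{H^3}=O(\delta^{1/2}),
$$
and with speed
\begin{equation}\label{speed}
c=1+\frac{\delta^2}2\,\frac Na\Big(1-\frac Na\Big)+O(\delta^{5/2}).
\end{equation}
For $a<1$ this is the planar flame. For $a>1$ it is curved.
\end{theo}

Our second main theorem is that this flame is stable. Let $V_*$ be its solenoidal part in \eqref{helm}.

\begin{theo}\label{T2}
If $\delta_0$ is small enough, each flame of Theorem \ref{T1} is nonlinearly orbitally stable, with asymptotic phase. More precisely, there is $\kappa>0$ with the following property. If
$$E_0:=\|\theta_0-\theta_*\|_{H^3_\beta}+\|V_0-V_*\|_{H^2}$$
is sufficiently small, then the solution of \eqref{model}, \eqref{helm} with data $(\theta_0,V_0)$ is global, and there is $x_0\in\RR$ such that
$$
\|\theta(t)-\theta_*(\cdot-x_0,\cdot)\|_{H^2_\beta}+\|V(t)-V_*(\cdot-x_0,\cdot)\|_{H^1}+\|u(t)-u_*(\cdot-x_0,\cdot)\|_{L^\infty}\le Ce^{-\kappa t}.
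$$
Moreover, $x_0$ and the supremum in $t$ of the left side tend to zero with $E_0$.
\end{theo}

The threshold $\delta_0$ is uniform for $a$ in compact subsets of $(0,\infty)$ that contain no odd integer. The displacement of the front is of order one in units of the flame thickness, and grows without bound as $a\to\infty$. These flames are thus not small perturbations of the planar one. As $a\to\infty$, the coefficient of $\delta^2$ in \eqref{speed} tends to $1/8$.

Our third theorem requires no smallness of $\delta$.

\begin{theo}\label{T3}
Let $\delta>0$ and $\mu>0$ be arbitrary. There are $\ell_c\in(0,\infty)$ and a sequence of curved traveling flames, in channels of widths $\ell_n\to\ell_c$, that converges to the planar flame. Every curved traveling flame, in any channel, has speed $c>1$.
\end{theo}

\subsection{Comments}
We describe here the relation to earlier work.

\emph{Planar waves.} Deflagration profiles of the compressible equations were constructed in \cite{GS}, among other places. The stability theory of \cite{LRTZ} was extended to physical viscosity, for strong detonations, in \cite{TZ}. These works are one-dimensional.

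\emph{Formal theory.} Equation \eqref{MS} is the standard weakly nonlinear model of hydrodynamic flame instability; see \cite{CS,Ma} for surveys, including comparisons with computation and experiment. The solutions \eqref{Fa} are due to Thual, Frisch and H\'enon \cite{TFH}. Their eigenvalues and eigenfunctions were found by Vaynblat and Matalon \cite{VM}. Section \ref{front} is a short self-contained account of these results, in the form we need, and we claim no novelty for them.

\emph{Nonplanar fronts.} Rigorous results are available for models that neglect thermal expansion. They include curved fronts of reaction--diffusion equations, recently \cite{SZ}, and fronts bent by gravity in the Boussinesq approximation \cite{TV,BCR}. A weakly nonlinear front equation, that of Kuramoto and Sivashinsky, was justified for a diffusive free boundary problem in \cite{BHL}. To our knowledge, the existence of a flame curved by its own expansion has not been proved before for the reacting Navier--Stokes equations, and neither has its stability.

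As recalled in \cite{LRTZ}, deflagrations are often modeled by reaction--diffusion equations at constant density. Our results mark a limit of this approximation. At $\delta=0$ the planar flame is stable in every channel, whereas for small $\delta>0$ the flow determines the shape of a stable flame as soon as $\ell$ exceeds about $2\pi/\delta$.

\emph{What is not proved.} We do not treat positive Mach number, Lewis number different from one, perturbations of the enthalpy, no-slip walls, or three dimensions. In Theorem \ref{T2}, the rate $\kappa$ and the admissible size of $E_0$ depend on $\delta$ and $a$. Theorem \ref{T3} is local, and says nothing about stability.

\subsection{Notes on the proof}
Let $\eta=\pi/\ell$. The difficulty is the presence of three lengths. The flame has thickness $1$, the potential flow that it induces extends over a distance $\eta^{-1}$, and its vortical wake extends over a distance $\eta^{-2}$. The wake also produces essential spectrum within $O(\eta^2)$ of the imaginary axis, which is the size of the eigenvalues to be determined.

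We write the equations in coordinates attached to the front, and remove the potential flow by an explicit Ansatz that satisfies the constraint exactly. The remaining flow is measured with the weight $e^{-\eta x/2}$. This weight is too weak to interfere with the potential flow, but it moves the spectrum of the wake to a distance of order $\eta$ from the axis. The linearized system is then triangular up to an error $O(\eta^{1/2})$, uniformly on the whole half-plane $\Re\lambda\ge0$. One set of estimates gives both existence and spectral stability. Weights of this kind go back to Sattinger \cite{Sa}.

For Theorem \ref{T3}, we reduce the steady linearized problem to a scalar integral equation, and show that its Leray--Schauder index is different for long and for short waves.

\subsection{Plan of the paper}
Section \ref{prelim} contains the linear estimates, and Section \ref{front} the analysis of \eqref{MS}. In Section \ref{tw} we prove Theorem \ref{T1}. In Section \ref{evalue} we study the eigenvalue equation, and in Section \ref{nonlin} we deduce Theorem \ref{T2}. Theorem \ref{T3} is proved in Section \ref{large}.

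\section{Preliminaries}\label{prelim}

Up to the end of Section \ref{nonlin}, $a$ is fixed and
$$\eta=\pi/\ell,\qquad \delta=2a\eta,\qquad Y=\eta y,$$
with $\eta$ small. Constants implied by $\lesssim$ do not depend on $\eta$, nor on the spectral parameter $\lambda$, which always satisfies $\Re\lambda\ge0$. We write $\nabla_0=(\partial_x,\partial_y)$ and $\nabla_0^\perp=(-\partial_y,\partial_x)$, and similarly $\Delta_0$, $\Div_0$, $\curl_0$. The subscript will matter once we change coordinates.

\subsection{Norms}
Expand $g=\sum_kg_k(x)e^{ikY}$, and put $\xi=\eta k$. For a normed space $B$ of functions of $x$, let
$$\|g\|_B=\Big(\sum_k(1+k^2)\|g_k\|_B^2\Big)^{1/2}.$$
We use the following choices, with $p\in\{2,\infty\}$ and $\gamma\in\{\beta,2\beta\}$:
$$
\|\cdot\|_p:\ B=L^p,\qquad \|\cdot\|_{p*}:\ B=e^{\eta x/2}L^p,\qquad \|\cdot\|_{(\gamma)}:\ B=e^{-\gamma|x|}L^2 .
$$
Thus the starred norms carry the weight $e^{-\eta x/2}$. We also set
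$$\|g\|_{(\gamma),2}=\|g\|_{(\gamma)}+\|\nabla_0g\|_{(\gamma)}+\|\nabla_0^2g\|_{(\gamma)}.$$
For functions of $Y$ alone, $|\cdot|_s$ is the $H^s$ norm, and a prime denotes $\partial_Y$.

If multiplication is bounded from $B_1\times B_2$ to $B_3$, then $\|gh\|_{B_3}\lesssim\|g\|_{B_1}\|h\|_{B_2}$, by Young's inequality in $k$. We use this without comment. For $B=H^1(\RR)$ we obtain the mixed Sobolev algebra $H^1_Y(H^1_x)$. Its norm dominates $\|\cdot\|_\infty$, and smooth functions act on it by composition. In particular, for smooth $\Phi$,
\begin{equation}\label{comp}
\|\Phi(\bt+\eta^2\vt)-\Phi(\bt)\|_\infty\lesssim\eta^2\qquad\text{if }\ \|\vt\|_{(\beta),2}\lesssim1 .
\end{equation}

\subsection{The planar flame}
Let $\cL=\partial_x^2-\partial_x+f'(\bt)$ and
$$
\langle g\rangle=\int g\,e^{-x}\bt'\,dx\Big/\int e^{-x}\bt'^2dx .
$$
Then $\cL\bt'=0$ and $\langle\cL g\rangle=0$. Moreover $\langle\bt'\rangle=1$ and, integrating by parts, $\langle\bt''\rangle=\frac12$. Let $\Pi$ be the projection onto the modes $|k|\le1/\eta$, and let $Qg=g-\bt'\,\Pi\langle g\rangle$.

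\begin{lem}\label{Lplanar}
For $\gamma\in\{\beta,2\beta\}$, the operator $\lambda-\cL-\partial_y^2$ commutes with $Q$ and is invertible on its range, with
$$
|\lambda|\,\|\vt\|_{(\gamma)}+\|\vt\|_{(\gamma),2}\lesssim\|(\lambda-\cL-\partial_y^2)\vt\|_{(\gamma)},\qquad \vt=Q\vt .
$$
\end{lem}

\begin{proof}
We argue as in \cite{Sa}. On $e^{-\gamma|x|}L^2$, the operator $\cL$ is sectorial. The real part of its essential spectrum is at most $\max\{\gamma^2-\gamma,\ \gamma^2+\gamma+f'(1)\}<0$. An eigenfunction with eigenvalue in $\Re\zeta\ge0$ is $O(e^x)$ at $-\infty$. Multiplied by $e^{-x/2}$, it becomes an $L^2$ eigenfunction of the self-adjoint operator $\partial_x^2-\frac14+f'(\bt)$, whose top eigenvalue is $0$ since $e^{-x/2}\bt'>0$. So the spectrum of $\cL$ in $\Re\zeta\ge0$ is the simple eigenvalue $0$, with spectral projection $\bt'\langle\cdot\rangle$.

Hence $|\zeta|\|g\|+\|g\|_{H^2}\lesssim\|(\zeta-\cL)g\|$ in the weighted norms, for $\Re\zeta\ge0$, provided that $\langle g\rangle=0$ or $\Re\zeta\ge1$. Apply this to each mode with $\zeta=\lambda+\xi^2$, noting that $|\zeta|\gtrsim|\lambda|+\xi^2$.
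\end{proof}

\subsection{The flow operators}\label{flowops}
On the mode $k$, the operator $\bK=\nabla_0\Delta_0^{-1}$ is convolution in $x$ with
\begin{equation}\label{kernel}
\tfrac12(\sgn x,\,-i\sgn\xi)\,e^{-|\xi||x|}\quad(k\ne0),\qquad\qquad (\mathbf 1_{x>0},\,0)\quad(k=0).
\end{equation}
Put $\bK^\perp=\nabla_0^\perp\Delta_0^{-1}$. Let $\PP=\bK^\perp\curl_0$ on the modes $k\ne0$, and $\PP=0$ on the mode $k=0$. For a field $R$ with our symmetries and with $\|R\|_2$ or $\|R\|_{2*}$ finite, $\curl_0R=0$ if and only if $\PP R=0$. Finally, let
$$\cO_\lambda=\lambda+\partial_x-\mu\Delta_0,\qquad [v]_\lambda=\eta^{-1/2}\|\cO_\lambda v\|_{2*},\qquad [v]^\flat=\eta^{-1/2}\|\cO_0v\|_2 .$$

\begin{lem}\label{Lflow}
We have
\begin{equation}\label{Kest}
\|\bK h\|_\infty+\|\bK h\|_{\infty*}+\eta\|\bK h\|_{2*}+\|\nabla_0\bK h\|_2+\|\nabla_0\bK h\|_{2*}\lesssim\|h\|_{(\beta)} .
\end{equation}
The projection $\PP$ is uniformly bounded for $\|\cdot\|_2$ and $\|\cdot\|_{2*}$. On functions with zero mean in $Y$, the operator $\cO_\lambda$ is invertible in both spaces, and
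\begin{align}
\|v\|_{\infty*}+|\lambda|\,\|v\|_{2*}+\|\nabla_0v\|_{2*}+\|\nabla_0^2v\|_{2*}&\lesssim[v]_\lambda,\label{Ostar}\\
\eta^{1/2}\big(\|v\|_\infty+\|\nabla_0v\|_2\big)+\|\partial_xv\|_2+\|\nabla_0^2v\|_2&\lesssim[v]^\flat .\label{Oflat}
\end{align}
The realizations of $\PP$, and those of $\cO_\lambda^{-1}$, agree on the intersection of the two spaces.
\end{lem}

\begin{proof}
The kernels \eqref{kernel} are bounded by $1$, also after multiplication by $e^{-\eta x/2}$. This gives the $L^\infty$ bounds in \eqref{Kest}.

The weight $e^{-\sigma x}$, $0\le\sigma\le\eta/2$, replaces $\partial_x$ by the symbol $i\nu+\sigma$, $\nu\in\RR$. For $k\ne0$ we have $|\xi|\ge\eta$, so the symbol of $-\Delta_0$ has real part at least $\nu^2+\frac34\xi^2$. This bounds $\nabla_0\bK$ and $\PP$. The bound on $\eta\bK h$ follows from $|i\nu+\eta/2|\ge\eta/2$.

The symbol of $\cO_\lambda$ is
$$m=\lambda+(1-2\mu\sigma)i\nu+\sigma+\mu(\nu^2+\xi^2-\sigma^2).$$
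For $\sigma=\eta/2$, we have $|m|\gtrsim\Re\lambda+\eta+\nu^2+\xi^2+|\Im\lambda+(1-\mu\eta)\nu|$. Therefore $|\lambda|+|\nu|+|\xi|\lesssim\eta^{-1/2}|m|$ and $\int|m|^{-2}d\nu\lesssim\eta^{-1}$, which gives \eqref{Ostar}. For $\sigma=\lambda=0$, we have $|m|\gtrsim|\nu|+\nu^2+\xi^2$ and $\int|m|^{-2}d\nu\lesssim\eta^{-2}$, which gives \eqref{Oflat}. Neither symbol vanishes for $0\le\sigma\le\eta/2$, so the convolution kernels do not depend on $\sigma$.
\end{proof}

\section{The front equation}\label{front}

Let $\cS G=G''+a|D|G-F_a'G'$ be the linearization of \eqref{MS} about $F_a$.

\begin{prop}[\cite{TFH,VM}]\label{Ppole}
Equations \eqref{poles} have a unique solution, and
$$F_a''+a|D|F_a-\tfrac12F_a'^2+s_a=0.$$
On even functions, $0$ is an algebraically simple eigenvalue of $\cS$, with eigenfunction $1$, and the rest of the spectrum is real and negative. Consequently, for $\Re\Lambda\ge0$, $\sigma\in\CC$, and $G$ even with zero mean,
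\begin{equation}\label{Sest}
|G|_3+|\Lambda|\,|G|_1+|\sigma|\lesssim|(\Lambda-\cS)G+\sigma|_1 ,
\end{equation}
and the map $(G,\sigma)\mapsto(\Lambda-\cS)G+\sigma$ is onto the even functions of $H^1$.
\end{prop}

\begin{proof}
Equations \eqref{poles} are the critical point equations of
$$2\sum_{j<k}\log\sinh\frac{b_k-b_j}2-a\sum_j|b_j|,$$
restricted to $b_{-j}=-b_j$, $0<b_1<\dots<b_N$. This function is strictly concave, tends to $-\infty$ at collisions, and is at most $(2N-1-a)\sum|b_j|$. So it has exactly one critical point.

Put $\chi_j(Y)=\frac12\cot\frac12(Y-ib_j)$, so that $F_a'=-2\sum_j\chi_j$. The function $\chi_j$ has residue $1$ at $ib_j$, tends to $\mp i/2$ as $\Im Y\to\pm\infty$, and satisfies $\chi_j'=-\frac14-\chi_j^2$. Its Fourier modes all have one sign, whence $|D|\chi_j=i\sgn(j)\chi_j'$. Equation \eqref{poles} reads
\begin{equation}\label{poles2}
2\sum_{k\ne j}\chi_k(ib_j)+ia\sgn j=0 .
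\end{equation}
We find
$$
F_a''-\tfrac12F_a'^2+a|D|F_a=N-2\sum_{j\ne k}\chi_j\chi_k-2ia\sum_j\sgn(j)\chi_j-2aN .
$$
By \eqref{poles2}, the right side has no poles. It is therefore equal to its limit at $i\infty$, which is $2N^2-2aN=-s_a$.

Let $E_n$ be the span of the $\chi_j$ and of the $e^{imY}$, $|m|\le n$. This is the space of periodic meromorphic functions with at most simple poles at the $ib_j$ and growth $O(e^{n|\Im Y|})$. From $\chi_j''=-2\chi_j\chi_j'$ and \eqref{poles2},
$$
\cS\chi_j=2\sum_{k\ne j}\big(\chi_k-\chi_k(ib_j)\big)\chi_j'=\sum_{k\ne j}\frac{\chi_k-\chi_j}{2\sinh^2\frac12(b_j-b_k)} .
$$
The second equality follows by comparing residues, both sides vanishing at $\pm i\infty$. The matrix on the right is symmetric and nonpositive, and its kernel corresponds to $\sum\chi_j$. Also $\cS1=0$. Hence $\cS$ is diagonalizable on $E_0$, with nonpositive eigenvalues and kernel spanned by $1$ and the odd function $F_a'$. For $n\ge1$, comparison of growth at $\pm i\infty$ gives
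$$\cS e^{\pm inY}\equiv n(a-2N-n)\,e^{\pm inY}\mod E_{n-1},$$
and $n(a-2N-n)<0$ because $a<2N+1$.

The operator $\cS$ has compact resolvent, and the $E_n$ are invariant with dense union. The range of each Riesz projection is finite-dimensional, so it is the image of some $E_n$. Thus we have found the whole spectrum, with multiplicities. Modulo constants, $\cS$ on even functions has spectrum in $\Re\Lambda<0$ and is a first-order perturbation of $\partial_Y^2$. This gives surjectivity and the bound on $G$ in \eqref{Sest}. The bound on $\sigma$ follows by taking the mean.
\end{proof}

\section{Traveling waves}\label{tw}

\subsection{Attached coordinates}
Let $F(Y)$ be even, with $F=\Pi F$. We replace $x$ by $x-F(Y)$, and keep the name $x$ for the new variable. The physical gradient becomes $\nabla=(\partial_x,\partial_y-\eta F'\partial_x)$. With
$$J=\begin{pmatrix}1&-\eta F'\\0&1\end{pmatrix},$$
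we have
\begin{equation}\label{piola}
\Div A=\Div_0(JA),\qquad \curl A=\curl_0(J^{-T}A),\qquad J^{-T}\nabla=\nabla_0,
\end{equation}
and
\begin{equation}\label{lap}
\Delta-\Delta_0=-2\eta F'\partial_x\partial_y+\eta^2F'^2\partial_x^2-\eta^2F''\partial_x .
\end{equation}
In this section, $\bK$ and $\PP$ are the operators of Section \ref{flowops} in the new coordinates.

Our unknown is $Z=(F,s,\vt,v)$, where $F$ has the same mean as $F_a$, $s\in\RR$, $\vt=Q\vt$, and $v$ has zero mean with $\Div_0v=0$. We set
\begin{equation}\label{ansatz}
c=1+\eta^2s,\qquad \theta=\bt+\eta^2\vt,\qquad u=c\be_1+\delta\nabla\theta+\delta(\bt-\bt')\be_1+\eta^2J^{-1}q,
\end{equation}
where
$$
q=d+v+\delta\bK n,\qquad d=-2a\bK^\perp(F'\bar f),\qquad n=\eta^{-2}\big(f(\theta)-\bar f\big).
$$
Since $(\bt-\bt')'=\bar f$, identity \eqref{piola} shows that the constraint in \eqref{model} holds for every $Z$. We may write $u=\bar u+\eta^2w$ and $\rho u=\be_1+\eta^2m$, with
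\begin{equation}\label{wm}
w=s\be_1-2aF'\bt'\be_2+\delta\nabla\vt+J^{-1}q,\qquad m=\rho(w-\delta\vt\be_1).
\end{equation}
The field $d$ carries the Darrieus--Landau effect. By \eqref{kernel},
\begin{equation}\label{d1}
(d_1)_k=a|k|F_k\;e^{-|\xi||\cdot|}*\bar f,\qquad\text{and}\qquad \big|e^{-|\xi||\cdot|}*\bar f-1\big|\lesssim|\xi|(1+|x|).
\end{equation}

It remains to make the following two residuals vanish:
$$\cN_1=\rho u\cdot\nabla\theta-\Delta\theta-f(\theta),\qquad \cN_2=\curl(\rho u\cdot\nabla u-\mu\Delta u).$$
If $\cN_2=0$, a periodic pressure exists, by symmetry.

\begin{lem}\label{Leq}
For every $Z$,
\begin{align}
\eta^{-2}\cN_1&=-(\cL+\partial_y^2)\vt+(F''+a|D|F+s+v_1)\bt'-F'^2\bt''+R_1,\label{E1}\\
\eta^{-2}\cN_2&=\curl_0(\cO_0v+R_2),\label{E2}
\end{align}
where, with $\cC=J^{-T}(\partial_x-\mu\Delta)J^{-1}-\cO_0$,
\begin{align*}
R_1&=\big[m\cdot\nabla\theta-(s+a|D|F+v_1)\bt'\big]+(\Delta_0-\Delta)\vt+\big[f'(\bt)\vt-n\big],\\
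R_2&=\cC q+J^{-T}\big[m\cdot\nabla u+\delta\mu(F''\bar f-F'^2\bar f')\be_1\big]-\delta\mu F''\bar f\be_1 .
\end{align*}
\end{lem}

\begin{proof}
We have $\rho u\cdot\nabla=\partial_x+\eta^2m\cdot\nabla$. Together with \eqref{planar} and \eqref{lap}, this gives \eqref{E1}.

For \eqref{E2}, write $\equiv$ for equality of $\curl_0$, and apply $\eta^{-2}J^{-T}(\partial_x-\mu\Delta)$ to each term of $u$ in \eqref{ansatz}. The term $\delta\nabla\theta$ contributes a gradient. The term $\delta(\bt-\bt')\be_1$ contributes
$$
\eta^{-2}\delta(\bar f-\mu\bar f')J^{-T}\be_1+\delta\mu(F''\bar f-F'^2\bar f')J^{-T}\be_1 .
$$
Since $J^{-T}\be_1=\be_1+\eta F'\be_2$, the first summand is $\equiv2aF'(\bar f-\mu\bar f')\be_2$. The last term of $u$ contributes $\cO_0q+\cC q$. Here $\cO_0\bK n\equiv0$. Also $\curl_0d=-2aF'\bar f$ and $\Delta_0d=-2a\nabla_0^\perp(F'\bar f)$, so that
$$\cO_0d\equiv-2aF'(\bar f-\mu\bar f')\be_2-\delta\mu F''\bar f\be_1 .$$
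The two terms of order one cancel. Adding $J^{-T}(m\cdot\nabla u)$ gives \eqref{E2}.
\end{proof}

\subsection{Remainder estimates}
Given $C_*$, let $\mathfrak B$ be the convex set of real $Z$ such that
$$|F|_3+|s|+\|\vt\|_{(2\beta),2}+[v]_0+[v]^\flat\le C_* .$$
Variations $\dot Z=(G,\dot s,\dot\vt,\dot v)$ satisfy the same linear constraints as $Z$, with $G$ of zero mean. We measure them in the weaker norm
$$
\tn{\dot Z}_\lambda=|G|_3+|\Lambda|\,|G|_1+|\dot s|+\|\dot\vt\|_{(\beta),2}+|\lambda|\,\|\dot\vt\|_{(\beta)}+[\dot v]_\lambda,\qquad \Lambda=\lambda/\eta^2 .
$$

\begin{lem}\label{Lrem}
For $Z\in\mathfrak B$, with constants depending on $C_*$,
\begin{align}
\|R_1\|_{(2\beta)}+\|R_2\|_2+\|R_2\|_{2*}&\lesssim\eta,\label{Rsize}\\
\|DR_1(Z)\dot Z\|_{(\beta)}+\|DR_2(Z)\dot Z\|_{2*}&\lesssim\eta\,\tn{\dot Z}_\lambda .\label{Rder}
\end{align}
\end{lem}

\begin{proof}
\emph{Bounds on the fields.} By \eqref{comp} and Taylor's formula,
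\begin{equation}\label{nb}
\begin{gathered}
\|n\|_{(2\beta)}+\|\nabla_0n\|_{(2\beta)}\lesssim1,\qquad \|n-f'(\bt)\vt\|_{(2\beta)}\lesssim\eta^2,\\
\|\rho-1\|_\infty+\|\nabla_0\rho\|_\infty+\|J^{\pm1}-I\|_\infty\lesssim\eta .
\end{gathered}
\end{equation}
Apply \eqref{Kest} to $n$, to $F'\bar f$ and to their first derivatives, and apply \eqref{Ostar}--\eqref{Oflat} to $v$. Since $\partial_yv_2=-\partial_xv_1$, we obtain
\begin{gather}
\|q\|_{\infty*}+\|\nabla_0q\|_{2*}+\|\nabla_0^2q\|_{2*}\lesssim1,\label{qstar}\\
\|\partial_xq\|_2+\|\partial_yq_2\|_2+\|\nabla_0^2q\|_2\lesssim1,\qquad \|q\|_\infty+\|\nabla_0q\|_2\lesssim\eta^{-1/2}.\label{qflat}
\end{gather}
As $q_2$ is odd, $\eta\|q_2\|\le\|\partial_yq_2\|$ in each of our norms. From \eqref{wm} we then get
\begin{equation}\label{mb}
\|m-\rho s\be_1\|_{\infty*}+\|\nabla w\|_{2*}\lesssim1,\qquad \|m\|_\infty+\|\nabla w\|_2\lesssim\eta^{-1/2}.
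\end{equation}
The first of these implies $\|m\bt'\|_{(2\beta)}\lesssim1$, because $\bt'$ decays at a rate greater than $2\beta+\eta/2$.

\emph{The term $R_2$.} We have $J^{-1}q=q+\eta F'q_2\be_1$ and
$$\Delta(\eta F'q_2)=\eta F'\Delta q_2+2\eta^2F''(\partial_y-\eta F'\partial_x)q_2+\eta^3F'''q_2 .$$
Since $F=\Pi F$, we have $\eta|F'''|_1\lesssim|F|_3$. Together with \eqref{lap}, this gives
\begin{equation}\label{Cq}
\|\cC q\|\lesssim\eta\big(\|\partial_xq\|+\|\partial_yq_2\|+\|\nabla_0^2q\|\big)
\end{equation}
both for $\|\cdot\|_2$ and for $\|\cdot\|_{2*}$. Next,
\begin{equation}\label{mu}
m\cdot\nabla u=\delta\bt'(m_1-\eta F'm_2)\be_1+\eta^2m\cdot\nabla w .
\end{equation}
By \eqref{mb}, both terms are $O(\eta)$ in both norms. The remaining terms of $R_2$ are localized and contain the factor $\delta$.

\emph{The term $R_1$.} Its second and third parts are $O(\eta)$, by \eqref{lap} and \eqref{nb}. In the first part,
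$$m\cdot\nabla\theta=(m_1-\eta F'm_2)\bt'+\eta^2m\cdot\nabla\vt,$$
and the last term is $O(\eta^{3/2})$. Furthermore,
$$
m_1-(s+d_1+v_1)=(\rho-1)(s+d_1+v_1)+\rho\big(\delta\partial_x\vt-\delta\vt+\delta(\bK n)_1+\eta F'q_2\big),
$$
which is $O(\eta)$ in $\|\cdot\|_{(2\beta)}$ after multiplication by $\bt'$. Finally, \eqref{d1} gives
$$\|(d_1-a|D|F)\bt'\|_{(2\beta)}\lesssim\eta|F|_3 .$$
This proves \eqref{Rsize}.

\emph{Derivatives.} The variations of $n$ and $\rho$ are $\dot n=f'(\theta)\dot\vt$ and $\dot\rho=-\delta\eta^2\rho^2\dot\vt$. By \eqref{Kest} and \eqref{Ostar}, the starred bounds in \eqref{qstar} and \eqref{mb} hold for $\dot q$, for $\dot m-\rho\dot s\be_1$, and for the variation of $\nabla w$, with $\tn{\dot Z}_\lambda$ on the right. Each term above is a product, and we differentiate one factor at a time.
\begin{itemize}
\item If the factor is $F$ or $s$, the estimate is unchanged, with $G=\Pi G$ or $\dot s$ in its place.
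\item If it is $\vt$, $n$ or $\rho$, the estimate is unchanged, with $\beta$ in place of $2\beta$.
\item If it is $q$, $m$ or $\nabla w$, we put the starred weight on that factor, and use unweighted bounds on the others.
\end{itemize}
The last case covers \eqref{Cq}, the terms containing $\bt'$, and $\eta^2m\cdot\nabla\dot\vt$, in the same way as before. It leaves only the two nonlocalized products:
\begin{align*}
\eta^2\|(\dot m-\rho\dot s\be_1)\cdot\nabla w\|_{2*}+\eta^2\|m\cdot(\nabla w)\dot{}\,\|_{2*}&\lesssim\eta^{3/2}\tn{\dot Z}_\lambda,\\
\eta^2\|(\dot m-\rho\dot s\be_1)\cdot\nabla\vt\|_{(\beta)}\lesssim\eta^2\|\dot m-\rho\dot s\be_1\|_{\infty*}\|\nabla\vt\|_{(2\beta)}&\lesssim\eta^2\tn{\dot Z}_\lambda .
\end{align*}
In the second line, the extra decay of $\vt$ absorbs the factor $e^{\eta x/2}$. This proves \eqref{Rder}.
\end{proof}

\subsection{The connection problem}

\begin{proof}[Proof of Theorem \ref{T1}]
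Apply $\PP$ to the field in \eqref{E2}, and apply $\Pi\langle\cdot\rangle$ and $Q$ to \eqref{E1}. With $h=v_1\bt'+R_1$, the equations $\cN_1=\cN_2=0$ become
\begin{align}
\cO_0v&=-\PP R_2,\label{F1}\\
F''+\Pi\big(a|D|F-\tfrac12F'^2\big)+s&=-\Pi\langle h\rangle,\label{F2}\\
(\cL+\partial_y^2)\vt&=Q(h-F'^2\bt'').\label{F3}
\end{align}
Regard the left side of \eqref{F2} as a map of $(F,s)\in H^3\times\RR$ into $H^1$, on even functions with the mean of $F$ fixed. Since $|(1-\Pi)g|_1\le\eta|g|_2$, it differs from the same map without $\Pi$ by $O(\eta)$ in $C^1$, on bounded sets. By Proposition \ref{Ppole} and the inverse function theorem, it has a Lipschitz inverse from a fixed neighborhood of $0$ to a neighborhood of $(F_a,s_a)$, uniformly in $\eta$. Any solution of \eqref{F2} satisfies $F=\Pi F$.

Given $Z\in\mathfrak B$, evaluate $R_1$ and $R_2$ at $Z$. Then solve \eqref{F1}, \eqref{F2}, \eqref{F3} in this order, using at each step the components already found. Call the result $\tilde Z$. By \eqref{Rsize} and Lemmas \ref{Lplanar} and \ref{Lflow},
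\begin{equation}\label{close}
[\tilde v]_0+[\tilde v]^\flat+\|h\|_{(2\beta)}+|\tilde F-F_a|_3+|\tilde s-s_a|\lesssim\eta^{1/2},
\end{equation}
and $\|\tilde\vt\|_{(2\beta),2}\le C_0|F_a|_3^2+O(\eta^{1/2})$, where $C_0$ does not depend on $C_*$. Take $C_*=1+|F_a|_3+|s_a|+C_0|F_a|_3^2$. Then $Z\mapsto\tilde Z$ maps $\mathfrak B$ into itself for small $\eta$.

By \eqref{Rder} and the same sequence of estimates, this map has Lipschitz constant $O(\eta^{1/2})$ for $\tn\cdot_0$. The set $\mathfrak B$ is complete for that norm, by weak compactness. So there is a unique fixed point $Z_*\in\mathfrak B$.

It gives a steady solution $(\theta_*,u_*)$. In the original coordinates, $\theta_*$ and $V_*$ solve a semilinear elliptic system. So they are smooth, and their derivatives of all orders have the decay recorded in the definition of $\mathfrak B$. The limit of $u_*$ at $+\infty$ is fixed by conservation of mass. The stated expansions follow from \eqref{close}, since $\eta^2s_a=\delta^2N(a-N)/(2a^2)$. If $N=0$, then $Z=0$ is the fixed point. If $N\ge1$, then $F_a$ is not constant, and the flame is curved.
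\end{proof}

\section{The eigenvalue equation}\label{evalue}

We now drop the stars from $\theta_*,u_*,\rho_*$. A dot denotes a perturbation. In the original coordinates, consider
\begin{equation}\label{eig}
\begin{aligned}
\rho(\lambda\dot\theta+\varpi\,\partial_x\theta)+D\cN_1(\dot\theta,\dot u)&=0,\\
\curl\big(\rho(\lambda\dot u+\varpi\,\partial_xu)\big)+D\cN_2(\dot\theta,\dot u)&=0,
\end{aligned}
\qquad\quad \dot u=\delta\nabla\dot\theta+\delta\bK\big(f'(\theta)\dot\theta\big)+\dot V,
\end{equation}
with $\Div\dot V=0$ and $\varpi\in\CC$. For $\varpi=0$ this is the eigenvalue equation. For $\lambda=0$, $\varpi=1$, it is the equation for a generalized eigenfunction above the translation mode.

\begin{prop}\label{Pspec}
Let $\eta$ be sufficiently small. If $\Re\lambda\ge0$ and $(\dot\theta,\dot V)\in H^3_\beta\times H^2$ solves \eqref{eig}, then there is $G_0\in\CC$ such that
$$(\dot\theta,\dot u)=-G_0\,\partial_x(\theta,u),\qquad \varpi=\lambda G_0 .$$
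In particular, the only eigenvalue with $\Re\lambda\ge0$ is $0$, and it is algebraically simple.
\end{prop}

\begin{proof}
\emph{Step 1: upstream decay.} By elliptic regularity, all derivatives of $\dot\theta$ and $\dot V$ lie in $L^2_\beta$ and $L^2$, respectively. The second equation of \eqref{eig} reads
$$
(\lambda+c\partial_x-\mu\Delta)\dot V=-\PP\big[\lambda(\rho-1)\dot u+(\rho u-c\be_1)\cdot\nabla\dot u+(\rho\dot u+\dot\rho u)\cdot\nabla u+\varpi\rho\,\partial_xu\big].
$$
Every term in the bracket contains one of $\rho-1$, $\rho u-c\be_1$, $\nabla u$. By \eqref{mb}, these can absorb the weight $e^{-\eta x/2}$ on $x<0$. So the modes $k\ne0$ of the bracket are square integrable both with and without that weight. The last assertion of Lemma \ref{Lflow} holds equally with $c\partial_x$ in place of $\partial_x$. It follows that $\dot V$ and its derivatives have finite starred norms. By \eqref{Kest}, so do $\dot u$ and its derivatives.

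\emph{Step 2: attached coordinates.} Pass to the coordinates of Section \ref{tw} defined by $Z_*=(F,s,\vt,v)$. Since $\langle\partial_x\theta\rangle=1+O(\eta^2)$ in $H^1$, there is a unique decomposition
$$
\dot\theta=-(G_0+G)\,\partial_x\theta+\eta^2\dot\vt,
$$
with $G_0$ constant, $G=\Pi G$ of zero mean, and $\dot\vt=Q\dot\vt$. Define $\dot v$ by
$$\dot u=-(G_0+G)\,\partial_xu+\eta^2\dot w,$$
where $\dot w$ is the variation of \eqref{wm} in the direction $(G,0,\dot\vt,\dot v)$:
\begin{equation}\label{wdot}
\begin{gathered}
\dot w=w^G+\delta\nabla\dot\vt+J^{-1}(\dot v+\delta\bK\dot n),\qquad \dot n=f'(\theta)\dot\vt,\\
w^G=-G'(2a\bt'+\delta\eta\,\partial_x\vt)\be_2+\eta G'q_2\be_1-2aJ^{-1}\bK^\perp(G'\bar f).
\end{gathered}
\end{equation}
The Ansatz \eqref{ansatz} satisfies the constraint identically in $Z$, and $\dot u$ satisfies the linearized constraint. Hence $\Div_0\dot v=0$. By Step 1, $\dot v$ has finite starred norms, and so its mean, which is constant in $x$, is zero.

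The residuals $\cN_1,\cN_2$ vanish at $Z_*$. Their linearizations may therefore be computed in attached coordinates, from \eqref{E1}--\eqref{E2}. By translation invariance, $G_0$ does not contribute to them. It enters \eqref{eig}, together with $\varpi$, only through $(\varpi-\lambda G_0)\rho\,\partial_x(\theta,u)$. This is exactly the effect of varying $s$ by
$$\dot s:=\eta^{-2}(\varpi-\lambda G_0).$$
With $\dot Z=(G,\dot s,\dot\vt,\dot v)$, we have $\tn{\dot Z}_\lambda<\infty$, and \eqref{eig} becomes
\begin{gather}
(\lambda-\cL-\partial_y^2)\dot\vt+(G''+a|D|G-\Lambda G+\dot s+\dot v_1)\bt'-2F'G'\bt''=-DR_1\dot Z-R_3,\label{L1}\\
\cO_\lambda\dot v=-\PP(DR_2\dot Z+R_4),\label{L2}
\end{gather}
where
\begin{align*}
R_3&=(\rho-1)\lambda\dot\vt-\Lambda G(\rho\,\partial_x\theta-\bt'),\\
R_4&=\rho J^{-T}(\lambda w^G-\Lambda G\,\partial_xu)-\delta\lambda\dot\vt\,\nabla_0\rho+(\rho J^{-T}J^{-1}-I)\,\lambda(\dot v+\delta\bK\dot n).
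\end{align*}
In $R_4$ we have dropped the gradients $\delta\lambda\bK\dot n$ and $\delta\lambda\nabla_0(\rho\dot\vt)$.

\emph{Step 3: the terms containing $\lambda$.} By \eqref{nb}, $\|R_3\|_{(\beta)}\lesssim\eta\tn{\dot Z}_\lambda$. We claim that also
$$\|R_4\|_{2*}\lesssim\eta\tn{\dot Z}_\lambda .$$
Indeed, $\eta|G'|_1\le|G|_1$ and $\eta\|q_2\|_{2*}\lesssim1$, while $\eta\bK^\perp(G'\bar f)=\partial_y\bK^\perp(G\bar f)$. So $\|w^G\|_{2*}\lesssim\eta^{-1}|G|_1$ by \eqref{Kest}, and hence $\|\lambda w^G\|_{2*}\lesssim\eta|\Lambda||G|_1$. Next, $\|\partial_xu\|_{2*}\lesssim\eta$ by \eqref{mb}. The second term of $R_4$ is $O(\eta^2)|\lambda|\|\dot\vt\|_{(\beta)}$. In the third, the matrix is $O(\eta)$, while \eqref{Ostar} and \eqref{Kest} give
$$|\lambda|\,\|\dot v+\delta\bK\dot n\|_{2*}\lesssim[\dot v]_\lambda+|\lambda|\,\|\dot\vt\|_{(\beta)} .$$

\emph{Step 4: conclusion.} By \eqref{L2}, \eqref{Rder} and Step 3,
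$$\|\dot v\|_{\infty*}\lesssim[\dot v]_\lambda\lesssim\eta^{1/2}\tn{\dot Z}_\lambda .$$
Apply $\Pi\langle\cdot\rangle$ to \eqref{L1}. By \eqref{close}, $|\Pi(F'G')-F_a'G'|_1\lesssim\eta^{1/2}|G|_3$. We obtain
$$|(\Lambda-\cS)G-\dot s|_1\lesssim\eta^{1/2}\tn{\dot Z}_\lambda .$$
By \eqref{Sest}, the same bound holds for $|G|_3+|\Lambda||G|_1+|\dot s|$. Applying $Q$ to \eqref{L1} and using Lemma \ref{Lplanar}, we get it also for the terms in $\dot\vt$. Altogether $\tn{\dot Z}_\lambda\lesssim\eta^{1/2}\tn{\dot Z}_\lambda$, with a constant independent of $\lambda$. So $\dot Z=0$ for small $\eta$, which is the assertion.
\end{proof}

\section{Nonlinear stability}\label{nonlin}

We now fix $\delta$ and return to the original coordinates. We use the following theorem of Pr\"uss, Simonett and Zacher \cite[Theorem 2.1 and Remark 2.2]{PSZ}.

\begin{prop}[\cite{PSZ}]\label{PSZ}
Let $X_1\subset X_0$ be densely embedded Banach spaces, $1<p<\infty$, and $X_p=(X_0,X_1)_{1-1/p,p}$. Consider
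$$W_t+A(W)W=B(W),$$
where $(A,B)$ is $C^1$ from a neighborhood of an equilibrium $W_*\in X_1$ in $X_p$ to $\mathcal L(X_1,X_0)\times X_0$, and $A(W_*)$ has maximal $L^p$ regularity. Let $\mathbf L$ be the linearization of $B(W)-A(W)W$ at $W_*$. Suppose that $0$ is a simple eigenvalue of $\mathbf L$, that its eigenvector is tangent to a $C^1$ curve of equilibria in $X_1$ through $W_*$, and that the rest of the spectrum lies in $\Re\lambda<0$. Then $W_*$ is stable in $X_p$. Solutions starting close to $W_*$ are global, and converge exponentially in $X_p$ to a point of that curve.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T2}]
With $u$ given by \eqref{helm}, system \eqref{model} is equivalent to
\begin{equation}\label{evol}
\begin{aligned}
\theta_t&=H:=(1+\delta\theta)\big(\Delta\theta+f(\theta)\big)-u\cdot\nabla\theta,\\
\PP\rho\PP\,V_t&=\mu\Delta V-\PP\Big(\rho u\cdot\nabla u+\delta\rho\,\bK\big(f'(\theta)H\big)-\delta H\nabla\rho\Big).
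\end{aligned}
\end{equation}
Here we have used $\PP(\rho\nabla\theta_t)=-\PP(\theta_t\nabla\rho)$. Take
$$W=(\theta-\theta_*,V),\qquad X_0=H^1_\beta\times L^2_\sigma,\qquad X_1=H^3_\beta\times H^2_\sigma,\qquad p=5,$$
where $\sigma$ indicates solenoidal fields. Then $X_1\subset X_p\subset H^{5/2}_\beta\times H^{3/2}$. On $X_p$, the functions $u$ and $e^{\beta|x|}\nabla\theta$ are bounded, and $\nabla u\in L^2$. Hence $u\cdot\nabla\theta\in H^1_\beta$ and $H\in L^2_\beta$. The argument of $\PP$ in \eqref{evol} lies in $L^2$, apart from its mean in $y$, which $\PP$ annihilates. The operator $\PP\rho\PP$ is positive definite on $L^2_\sigma$, and depends smoothly on $\theta\in L^\infty$. So \eqref{evol} has the required form, with
$$A(W)=\operatorname{diag}\big(-(1+\delta\theta)\Delta,\ -\mu(\PP\rho\PP)^{-1}\Delta\big).$$
At $W_*$, the first entry is elliptic with smooth coefficients. The second is self-adjoint and nonnegative for the inner product weighted by $\rho$. Both are sectorial on Hilbert spaces, so they have maximal regularity \cite{dS}. The translates of the flame form a smooth curve of equilibria in $X_1$.

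It remains to check that the spectrum of $\mathbf L$ in $\Re\lambda\ge0$ consists of eigenvalues. Up to an invertible triangular factor, $\lambda-\mathbf L$ is the operator in \eqref{eig} with $\varpi=0$, and with $\PP$ in place of $\curl$. In its first equation, the terms containing $\nabla\theta_*$ are compact, since $\nabla\theta_*$ decays faster than $e^{-\beta|x|}$. Modulo compact operators it is therefore triangular, with diagonal entries
$$
\lambda\rho_*+\rho_*u_*\cdot\nabla-\Delta-f'(\theta_*)\qquad\text{and}\qquad \lambda\PP\rho_*+c\,\partial_x-\mu\Delta .
$$
For the second entry we have used that $\rho_*u_*-c\be_1$ and $\nabla u_*$ tend to zero as $|x|\to\infty$.

The first entry is Fredholm. Indeed, its limits at $\mp\infty$ are invertible in the weighted space, their symbols having real parts at least $c\beta-\beta^2>0$ and $-c\beta-\beta^2-f'(1)>0$, as $c$ is close to $1$. The second entry is invertible by the Lax--Milgram lemma and Poincar\'e's inequality, since fields in $L^2_\sigma$ have zero mean in $y$.

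Thus $\lambda-\mathbf L$ is Fredholm for $\Re\lambda\ge0$. Its index is zero, because $\mathbf L$ is a lower-order perturbation of $-A(W_*)$ and so has large positive $\lambda$ in its resolvent set. Proposition \ref{Pspec} now gives the spectral hypotheses of Proposition \ref{PSZ}, and the theorem follows.
\end{proof}

\section{Arbitrary heat release}\label{large}

In this section, $\delta>0$ is fixed and arbitrary, and $\eta=\pi/\ell$ is a free parameter. We write $T=1+\delta\theta$ and $\bar T=1+\delta\bt$.

\subsection{The speed}
For a steady flame, the mass flux $j=\rho u$ is solenoidal, with total flux $c\ell$ through each cross section, and
\begin{equation}\label{steadyT}
j\cdot\nabla\theta=\Delta\theta+f(\theta).
\end{equation}
By the maximum principle, $0<\theta<1$. Define functions $P$, $g$ on $(0,1)$ by $P(\bt)=\bt'$ and $g(\bt)=e^{-x}\bt'$. The following identity adapts the variational argument of Benguria and Depassier \cite{BD}.

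\begin{lem}\label{Lspeed}
Every traveling flame satisfies
$$
(c-1)\,\ell\int_0^1g=\int_\RR\int_0^\ell\frac{gf}{P^2}(\theta)\,\big|\nabla\theta-P(\theta)\be_1\big|^2dy\,dx .
$$
In particular, $c>1$ if the flame is curved.
\end{lem}

\begin{proof}
By \eqref{planar}, $g'=-gf/P^2$, and this function is bounded. Multiply \eqref{steadyT} by $g(\theta)$ and integrate over the channel:
$$
c\ell\int_0^1g=\iint\frac{gf}{P^2}\big(|\nabla\theta|^2+P^2\big)=\iint\frac{gf}{P^2}|\nabla\theta-P\be_1|^2+2\ell\int_0^1\frac{gf}P .
$$
Applied to the planar flame, this gives $2\int_0^1gf/P=\int_0^1g$.
\end{proof}

\subsection{The steady linearized problem}
Write $j=c\be_1+\nabla^\perp\psi$, $u=Tj$ and $\omega=\curl u$, with $\psi$ and $\omega$ odd. The steady equations are \eqref{steadyT} and
\begin{equation}\label{steadyF}
\omega=\Div(T\nabla\psi)-\delta c\,\partial_y\theta,\qquad \mu\Delta\omega=j\cdot\nabla\omega+\partial_xj\cdot\nabla u_2-\partial_yj\cdot\nabla u_1 .
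\end{equation}
Linearize about the planar flame at a wave number $\xi>0$. Denote the perturbations of $\theta$, $j_1$, $\omega$ by $\Theta\cos\xi y$, $M\cos\xi y$, $\Omega\sin\xi y$. Then
\begin{equation}\label{lin}
(\xi^2-\cL)\Theta=-\bt'M,\qquad \cO\Omega=-\delta\xi\bt'M,\qquad \cH M=\xi\Omega-\delta\xi^2\Theta,
\end{equation}
where $\cO=\partial_x-\mu\partial_x^2+\mu\xi^2$ and $\cH=-\partial_x\bar T\partial_x+\xi^2\bar T$. Eliminating $\Theta$ and $\Omega$, we get $M=\cB(\xi)M$, with
$$
\cB(\xi)M=\delta\xi^2\,\cH^{-1}\big[(\xi^2-\cL)^{-1}-\cO^{-1}\big](\bt'M).
$$
Let $\mathcal X$ be the space of continuous functions with norm $\sup e^{-\beta|x|}|M|$. The operator $\cB(\xi)$ maps $\mathcal X$ into bounded Lipschitz functions, so it is compact on $\mathcal X$. It is analytic in $\xi>0$. When $I-\cB(\xi)$ is invertible, let $\iota(\xi)=\pm1$ be its Leray--Schauder index, that is, the parity of the number of real eigenvalues of $\cB(\xi)$ greater than $1$.

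\begin{lem}\label{Lindex}
The operator $I-\cB(\xi)$ is invertible for all large $\xi$, with $\iota=+1$, and for all small $\xi>0$, with $\iota=-1$.
\end{lem}

\begin{proof}
For large $\xi$, the maximum principle shows that each of the three inverses is $O(\xi^{-2})$ on $L^\infty$. So $\|\cB(\xi)\|=O(\xi^{-2})$.

Now let $\xi\to0$, and let $\|M\|_{\mathcal X}\le1$. By the proof of Lemma \ref{Lplanar},
$$\xi^2(\xi^2-\cL)^{-1}(\bt'M)=\langle\bt'M\rangle\bt'+O(\xi^2)\quad\text{in }L^1 .$$
Since $\xi\|h\|^2_{L^\infty}\lesssim\int h\cH h$, the operator $\cH^{-1}$ is $O(\xi^{-1})$ from $L^1$ to $L^\infty$. Thus
$$
\cB M=\delta\langle\bt'M\rangle h_1-\delta h_2+O(\xi),\qquad h_1=\cH^{-1}\bt',\quad h_2=\xi^2\cH^{-1}\cO^{-1}(\bt'M).
$$

The kernel of $\cO^{-1}$ is bounded by $1$, and $\xi^2\cH^{-1}$ is a contraction on $L^\infty$. So $h_2=O(1)$ and $(\bar Th_2')'=O(\xi^2)$. By interpolation $h_2'=O(\xi)$, whence $h_2=h_2(0)+O(\xi)$ in $\mathcal X$.

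Next, $h_1>0$ and $\xi^2\int\bar Th_1=1$. Therefore $\bar Th_1'=\xi^2\int_{-\infty}^x\bar Th_1-\bt$ has modulus at most $1$. The Cauchy--Schwarz inequality for the form of $\cH$, with the test function $e^{-\xi|x|}$, gives $\int\bt'h_1\gtrsim\xi^{-1}$. Hence $h_1(0)\gtrsim\xi^{-1}$, and $h_1=h_1(0)(1+O(\xi))$ in $\mathcal X$.

It follows that $\cB M=l(M)h_1+EM$, where $\|E\|=O(\xi)$ and
$$l(M)=\delta\langle\bt'M\rangle-\delta h_2(0)/h_1(0)=\delta\langle\bt'M\rangle+O(\xi).$$
For $0\le t\le1$, we have $l\big((I-tE)^{-1}h_1\big)=\delta h_1(0)(1+O(\xi))>1$. So $I-h_1\otimes l-tE$ is invertible for all these $t$. At $t=0$, the only nonzero eigenvalue of $h_1\otimes l$ is $l(h_1)>1$, and it is simple. Thus $\iota=-1$.
\end{proof}

\subsection{Bifurcation}

\begin{proof}[Proof of Theorem \ref{T3}]
By Lemma \ref{Lindex} and analyticity, $I-\cB(\xi)$ fails to be invertible at only finitely many $\xi>0$, and $\iota$ changes at one of them at least. Let $\xi_c$ be the largest point at which it changes.

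Write \eqref{steadyT} and \eqref{steadyF} in the variables $(x,Y)$, and add the phase condition $\int_0^\pi\langle\theta-\bt\rangle dY=0$. This defines a smooth map of $\eta>0$ and
$$W=(\theta-\bt,\,c-1,\,\psi,\,\omega)\in H^4_\beta\times\RR\times H^4\times H^4$$
into $H^2_\beta\times\RR\times H^2\times H^2$, which vanishes at $W=0$. Its derivative there is diagonal in the Fourier modes. On the mode $k=0$ it is, up to sign,
$$(\Theta,\dot c)\mapsto(\cL\Theta-\dot c\,\bt',\ \langle\Theta\rangle),$$
which is invertible. On the mode $k\ge1$ it is given by \eqref{lin}, with $\xi=k\eta$.

Deleting the two terms containing $\bt'M$ leaves an invertible triangular elliptic operator. The deleted terms are localized and of lower order, hence compact. Composing with the inverse of the triangular operator, we put the problem in the form
$$W-\cK(\eta)W+O(\|W\|^2)=0,$$
with $\cK(\eta)$ compact. On the mode $k\ge1$, the nonzero eigenvalues of $\cK(\eta)$ are those of $\cB(k\eta)$, with the same multiplicities. Indeed, the two operators are products of the same two factors in opposite orders, and their generalized eigenfunctions are smooth. So the index of $I-\cK(\eta)$ is $\prod_{k\ge1}\iota(k\eta)$.

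By the choice of $\xi_c$, this index changes as $\eta$ crosses $\xi_c$. We now apply Krasnosel'skii's theorem \cite[Sections II.3--II.4]{Ki}: for a smooth equation of this form, an isolated parameter value at which the index changes is a bifurcation point. We obtain solutions $W_n\ne0$, with $W_n\to0$ and $\eta_n\to\xi_c$. By elliptic regularity they are traveling flames. We put $\ell_c=\pi/\xi_c$.

To see that these flames are curved, note that a subsequence of $W_n/\|W_n\|$ converges to a nonzero element of $\ker(I-\cK(\xi_c))$. This element contains only modes $k\ge1$. If a solution of \eqref{lin} has $\Theta=0$ on $x>0$, then $M=\Omega=0$ there, and the solution is trivial by uniqueness for ordinary differential equations. So $\partial_y\theta_n\ne0$ at some fixed point with $x>0$, for large $n$ in the subsequence. At that point $\theta_n>\theta_i$. Lemma \ref{Lspeed} completes the proof.
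\end{proof}

\begin{rem}
The two parts of the paper can be checked against each other. For small $\delta$ and $\xi$, the leading eigenvalue of $\cB(\xi)$ is approximately $\delta/(2\xi)$. It equals $1$ at the width $2\pi/\delta$, that is, at $a=1$. Likewise, for the flames of Theorem \ref{T1}, Lemma \ref{Lspeed} gives to leading order that $c-1$ is $\eta^2$ times the mean of $\frac12F_a'^2$, and this mean is $s_a$.
\end{rem}

\begin{thebibliography}{LRTZ}

\bibitem[Al]{Al} T. Alazard, \emph{Low Mach number flows and combustion}, SIAM J. Math. Anal. 38 (2006), 1186--1213.

\bibitem[BD]{BD} R. D. Benguria and M. C. Depassier, \emph{Speed of fronts of the reaction-diffusion equation}, Phys. Rev. Lett. 77 (1996), 1171--1173.

\bibitem[BCR]{BCR} H. Berestycki, P. Constantin and L. Ryzhik, \emph{Non-planar fronts in Boussinesq reactive flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 23 (2006), 407--437.

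\bibitem[BNS]{BNS} H. Berestycki, B. Nicolaenko and B. Scheurer, \emph{Traveling wave solutions to combustion models and their singular limits}, SIAM J. Math. Anal. 16 (1985), 1207--1242.

\bibitem[BHL]{BHL} C.-M. Brauner, J. Hulshof and L. Lorenzi, \emph{Rigorous derivation of the Kuramoto--Sivashinsky equation in a 2D weakly nonlinear Stefan problem}, Interfaces Free Bound. 13 (2011), 73--103.

\bibitem[CS]{CS} P. Clavin and G. Searby, \emph{Combustion Waves and Fronts in Flows}, Cambridge University Press, 2016.

\bibitem[Da]{Da} G. Darrieus, \emph{Propagation d'un front de flamme}, presented at La Technique Moderne, 1938.

\bibitem[dS]{dS} L. de Simon, \emph{Un'applicazione della teoria degli integrali singolari allo studio delle equazioni differenziali lineari astratte del primo ordine}, Rend. Sem. Mat. Univ. Padova 34 (1964), 205--223.

\bibitem[GS]{GS} I. Gasser and P. Szmolyan, \emph{A geometric singular perturbation analysis of detonation and deflagration waves}, SIAM J. Math. Anal. 24 (1993), 968--986.

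\bibitem[Ki]{Ki} H. Kielh\"ofer, \emph{Bifurcation Theory}, 2nd ed., Springer, 2012.

\bibitem[La]{La} L. D. Landau, \emph{On the theory of slow combustion}, Acta Physicochim. URSS 19 (1944), 77--85.

\bibitem[LRTZ]{LRTZ} G. Lyng, M. Raoofi, B. Texier and K. Zumbrun, \emph{Pointwise Green function bounds and stability of combustion waves}, J. Differential Equations 233 (2007), 654--698.

\bibitem[MS]{MS} A. Majda and J. Sethian, \emph{The derivation and numerical solution of the equations for zero Mach number combustion}, Combust. Sci. Technol. 42 (1985), 185--205.

\bibitem[Ma]{Ma} M. Matalon, \emph{The Darrieus--Landau instability of premixed flames}, Fluid Dyn. Res. 50 (2018), 051412.

\bibitem[MiS]{MiS} D. M. Michelson and G. I. Sivashinsky, \emph{Nonlinear analysis of hydrodynamic instability in laminar flames, II}, Acta Astronaut. 4 (1977), 1207--1221.

\bibitem[PSZ]{PSZ} J. Pr\"uss, G. Simonett and R. Zacher, \emph{On convergence of solutions to equilibria for quasilinear parabolic problems}, J. Differential Equations 246 (2009), 3902--3931.

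\bibitem[Sa]{Sa} D. H. Sattinger, \emph{On the stability of waves of nonlinear parabolic systems}, Adv. Math. 22 (1976), 312--355.

\bibitem[SZ]{SZ} W.-J. Sheng and X.-T. Zhang, \emph{Curved fronts of combustion reaction-diffusion equations}, arXiv:2603.19767.

\bibitem[Si]{Si} G. I. Sivashinsky, \emph{Nonlinear analysis of hydrodynamic instability in laminar flames, I}, Acta Astronaut. 4 (1977), 1177--1206.

\bibitem[TZ]{TZ} B. Texier and K. Zumbrun, \emph{Transition to longitudinal instability of detonation waves is generically associated with Hopf bifurcation to time-periodic galloping solutions}, Comm. Math. Phys. 302 (2011), 1--51.

\bibitem[TV]{TV} R. Texier-Picard and V. Volpert, \emph{Probl\`emes de r\'eaction-diffusion-convection dans des cylindres non born\'es}, C. R. Acad. Sci. Paris S\'er. I 333 (2001), 1077--1082.

\bibitem[TFH]{TFH} O. Thual, U. Frisch and M. H\'enon, \emph{Application of pole decomposition to an equation governing the dynamics of wrinkled flame fronts}, J. Physique 46 (1985), 1485--1494.

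\bibitem[VM]{VM} D. Vaynblat and M. Matalon, \emph{Stability of pole solutions for planar propagating flames, I and II}, SIAM J. Appl. Math. 60 (2000), 679--702 and 703--728.

\end{thebibliography}

\end{document}
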